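\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmintro}[thmintro]{Example}
\newtheorem{df}[thm]{Definition}
\newtheorem{NN}[thm]{}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\dn}{\dim_{\rm nuc}}
\newcommand{\Z}{\mathcal Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\rk}{{\rm rk}}
\newcommand{\Her}{{\rm Her}}
\newcommand{\bE}{\mathbf E}
\newcommand{\bI}{\mathbf I}
\newcommand{\CA}{$C^*$-algebra}
\renewcommand{\phi}{\varphi}

\title{Nuclear dimension of extensions by simple and by real rank zero $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

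\begin{abstract}
Let $I$ be an ideal of a separable \CA\ $E$. We show that the nuclear dimension of $E$ is the larger of the nuclear dimensions of $I$ and $E/I$ whenever $I$ is simple or has real rank zero. The quotient is arbitrary, the ideal need not be stable, and the extension need not be full or essential. This answers the extension problem for nuclear dimension for these ideals, and for all ideals with a finite ideal lattice.

For an arbitrary ideal the problem remains open. In that generality we lower the Winter--Zacharias bound by one, to $\dn I+\dn E/I$.
\end{abstract}

\section{Introduction}

The covering dimension of a compact metric space is the larger of the dimensions of a closed subset and of its complement. When Winter and Zacharias introduced nuclear dimension \cite{WZ}, they proved that every extension $0\to I\to E\to A\to 0$ satisfies
\begin{equation}\label{WZbound}
\max\{\dn I,\dn A\}\le \dn E\le \dn I+\dn A+1 .
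\end{equation}
The extension problem asks whether the lower bound is always attained:
\begin{equation}\label{max}
\dn E=\max\{\dn I,\dn A\}.
\end{equation}
It is Problem LXXXII of \cite{STW}; see also the introduction of \cite{ENSW}.

Brake and Winter proved \eqref{max} for the Toeplitz algebra \cite{BW}. It was then proved for commutative quotients with ideal $\mathcal K$ \cite{GT}, for full extensions of $\mathcal O_\infty$-stable algebras by stable AF algebras \cite{Easo,Ev}, and for essential extensions of $C(X)$ by stable Kirchberg algebras \cite{ENSW}. In each case the ideal is stable of real rank zero, and the quotient is of a special kind. Separable nuclear $\Z$-stable algebras are now known to have nuclear dimension at most one \cite{OAI}, which settles the case where $I$ and $A$ are both $\Z$-stable. Most recently, Evington, Faurot and Schafhauser \cite{EFS} studied extensions and graph algebras through a variant which they call faithful nuclear dimension. They record \eqref{max} as open, and some special cases of our results may also be covered by their work.

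Our first two theorems place no condition on the quotient or on the Busby invariant.

\begin{thmintro}\label{A}
Let $I$ be a simple ideal of a separable \CA\ $E$. Then $\dn E=\max\{\dn I,\dn E/I\}$ (see Theorem \ref{Tsimple}).
\end{thmintro}

\begin{thmintro}\label{B}
The same formula holds if $I$ has real rank zero (see Theorem \ref{TRR0}).
\end{thmintro}

\begin{corintro}\label{C}
The formula holds if $I$ has a finite composition series in which each subquotient is simple or has real rank zero. In particular it holds if $I$ has finitely many ideals. A separable \CA\ with finitely many ideals has nuclear dimension $0$, $1$ or $\infty$.
\end{corintro}

\begin{exmintro}
Let $I$ be the Razak--Jacelon algebra, which is stably projectionless and has a bounded trace. Let $A$ be the Cuntz--Toeplitz algebra $\mathcal T_2$, which is neither $\Z$-stable nor quasidiagonal. Both have nuclear dimension one \cite{CE,Easo}, so \eqref{WZbound} gives $\dn E\le3$. By Theorem \ref{A}, every such extension has $\dn E=1$.
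\end{exmintro}

We do not prove \eqref{max} for all ideals; Remark \ref{Rend} explains where the method stops. In general we obtain the following.

\begin{thmintro}\label{E}
For every ideal $I$ of a separable \CA\ $E$, one has $\dn E\le\dn I+\dn E/I$ (see Theorem \ref{Tsum}).
\end{thmintro}

Together with \cite{OAI}, this determines $\dn E$ up to one whenever the ideal or the quotient is $\Z$-stable.

One step in the proof of Theorem \ref{A} has a parallel in the classification of extensions by Gabe, Lin and Ng \cite{GLN}. Their ideals have continuous scale: the tails of an approximate unit are Cuntz below every nonzero positive element. The corona is then purely infinite, so a map into it is determined by its $KK$-class up to asymptotic Murray--von Neumann equivalence. They make this equivalence exact by reindexing, following \cite{PW}, and implement it by a unitary.

We prove a similar uniqueness statement for a single colour of a nuclear dimension approximation, in place of the Busby invariant. The role of the tails is played by \emph{thin} elements, which are defined by the same comparison condition and exist whatever the scale of $I$. A colour is a homomorphism from a cone, so there is no $KK$-obstruction, and an explicit homotopy replaces the Kirchberg--Phillips theorem. The result (Theorem \ref{Texcise}) is that a suitably prepared colour is unitarily equivalent to the same colour with a thin part removed. We then remove thin walls from the sum of a colour of $I$ and a colour of $A$, and show that what remains is a single colour.

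Several other ideas are borrowed. The use of Lin's theorem on almost commuting matrices in this problem is due to \cite{BW}, and uniqueness theorems for cones drive \cite{GT,Easo,Ev,ENSW}. Giving the overlap of two colours to one of them is modelled on the union theorem for asymptotic dimension \cite{BD}. The cyclic shift in Theorem \ref{Texcise} is Voiculescu's \cite{Voi}, and the way thin elements are moved follows the proof of property (SI) by Matui and Sato \cite{MS}. The walls are an analogue of the small boundary property in dynamics.

\medskip
The paper is arranged as follows.

Section 2: We fix notation and collect facts about maps of one colour.

Section 3: We describe the colours of the ideal and of the quotient inside an ultrapower.

Section 4: We merge two colours, and prove Theorems \ref{B} and \ref{E}.

Section 5: We introduce thin elements and prove the uniqueness theorem.

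Section 6: We construct the walls, and prove Theorem \ref{A} and Corollary \ref{C}.

\section{Preliminaries}

By \eqref{WZbound}, only upper bounds for $\dn E$ are at issue, and we may assume that $I$ and $A=E/I$ have finite nuclear dimension. Adjoining a unit does not change nuclear dimension \cite[Remark 2.11]{WZ}. So \emph{from now on $E$ is unital, separable and nuclear.} We write c.p.\ for completely positive, and c.p.c.\ for completely positive and contractive.

\begin{df}
Fix a free ultrafilter $\omega$ on $\mathbb N$, and write $C_\omega$ for the ultrapower of a \CA\ $C$. Then $(C_\omega)_\omega$ is the ultrapower of $C$ along $\omega\otimes\omega$, and $C_{\mathcal U}$ denotes either of the two. By \emph{reindexing} we mean Kirchberg's $\ep$-test \cite[Lemma A.1]{Kir}: countably many conditions on bounded elements of $C_{\mathcal U}$, or on bounded sequences of maps, can be met exactly if any finite number of them can be met approximately.
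\end{df}

\begin{NN}\label{oz}
A c.p.\ order zero map $\phi:D\to C$ with unital domain has the form $\phi(x)=\phi(1)\hat\phi(x)$. Here $\hat\phi:D\to\phi(D)''\subset C^{**}$ is a homomorphism commuting with $\phi(1)$, and $\hat\phi(1)$ is the support of $\phi(1)$ \cite{WZ0}. If $D$ is finite dimensional, c.p.c.\ order zero maps from $D$ lift along quotient maps, and their defining relations are weakly stable (see \cite[Sections 1, 2]{WZ}).
\end{NN}

\begin{df}
A c.p.\ map $\theta:E\to C_{\mathcal U}$ is \emph{monochromatic} if it is induced by a bounded family of maps $\phi_k\psi_k$, where $F_k$ is finite dimensional, $\psi_k:E\to F_k$ is c.p., and $\phi_k:F_k\to C$ is c.p.\ of order zero.
\end{df}

On a matrix algebra, an order zero map multiplies all norms by the same constant. Rescaling block by block, we may thus assume that $\|\phi_k\|\le1$ and $\|\psi_k\|\le\|\theta\|$.

\begin{rem}\label{mono}
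The following facts will be used without further comment.

(1) If $F$ is finite dimensional, $\psi:E\to F$ is c.p.\ and $\phi:F\to C_{\mathcal U}$ has order zero, then $\phi\psi$ is monochromatic, by \ref{oz}.

(2) Let $M$ be an ultraproduct of finite dimensional algebras $G_k$, and let $\eta:M\to C_\omega$ be induced by c.p.c.\ order zero maps $G_k\to C$. Then $\eta\beta$ is monochromatic for every c.p.\ map $\beta:E\to M$, by the Choi--Effros lifting theorem.

(3) Monochromatic maps are closed under bounded point-norm limits (by reindexing) and under conjugation by unitaries. A bounded sequence of monochromatic maps into $E_\omega$ induces a monochromatic map into $(E_\omega)_\omega$.

(4) If the inclusion $E\to E_{\mathcal U}$ is a point-norm limit of sums of $n+1$ monochromatic maps, then $\dn E\le n$. Indeed, the norm of each summand is at most that of the sum, which tends to $1$.
\end{rem}

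\begin{lem}\label{Lorth}
For each $\ep>0$ there is $\lambda>0$ with the following property. If $\theta_1,\theta_2:E\to C_{\mathcal U}$ are monochromatic of norm at most $2$ and $\|\theta_1(1)\theta_2(1)\|\le\lambda$, then $\theta_1+\theta_2$ is within $\ep$, in norm, of a monochromatic map. In particular, if $\theta_1(1)\theta_2(1)=0$, then $\theta_1+\theta_2$ is monochromatic.
\end{lem}

\begin{proof}
It suffices to treat one pair $\theta_i=\phi_i\psi_i:E\to C$ with $\|\phi_i\|\le1$, $\|\psi_i\|\le2$ and $\|\theta_1(1)\theta_2(1)\|\le2\lambda$. Fix $t>0$, and let $q_i$ be the spectral projection of $\psi_i(1)$ for $[t,2]$. By the Cauchy--Schwarz inequality, compressing $\psi_i$ by $q_i$ changes it by at most $3\sqrt t$. Put $s_i=\phi_i(q_i)\le t^{-1}\theta_i(1)$. Then
\[
\|s_1s_2\|\le\|s_1^{1/2}s_2^{1/2}\|\le t^{-1}\|\theta_1(1)^{1/2}\theta_2(1)^{1/2}\|\le \sigma:=t^{-1}\sqrt{2\lambda}.
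\]
Comparing squares, $|s_1-s_2|$ is within $2\sqrt\sigma$ of $s_1+s_2$. So $s_1$ and $s_2$ are within $\sqrt\sigma$ of the orthogonal elements $(s_1-s_2)_+$ and $(s_2-s_1)_+$. Functional calculus gives orthogonal positive contractions $e_1,e_2\in C$ with $\|(1-e_i)s_i\|\le2\sqrt\sigma$.

By \cite[Lemma 3.6]{KW}, the restriction of $\phi_i$ to the corner of $q_i$ is close to a c.p.c.\ order zero map into $\overline{e_iCe_i}$. The error depends only on $\sigma$ and tends to $0$ with $\sigma$. The sum of the two new maps has order zero. Choose first $t$ and then $\lambda$.
\end{proof}

\begin{NN}\label{Zfacts}
We recall three facts about a separable nuclear $\Z$-stable \CA\ $I$. Traces are densely defined and lower semicontinuous, and $\rk_\tau(x)=\lim_n\tau(x^{1/n})$.

(Z1) There are isomorphisms $\sigma_k:I\otimes\Z\to I$ with $\sigma_k(x\otimes1)\to x$ for all $x\in I$ \cite[Theorem 2.2]{TW}. Suppose we are given a separable subset $S\subset I_\omega$ and c.p.c.\ order zero maps $\eta_k:G_k\to I$ with $G_k$ finite dimensional. Passing to a subsequence of $(\sigma_k)$, we may replace $\eta_k$ by $\sigma_k(\eta_k(\cdot)\otimes1)$ without changing the induced map. The unital homomorphisms $\zeta_k=\sigma_k(1\otimes\cdot):\Z\to M(I)$ then commute with $\eta_k(G_k)$, and we may arrange that $\zeta=(\zeta_k)$ commutes with $S$.

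(Z2) There is $y\in\Z_+$ whose distribution under the unique trace $\tau_\Z$ is Lebesgue measure on $[0,1]$ \cite[Theorem 2.1]{Ror}. Every trace on $I\otimes\Z$ has the form $\tau\otimes\tau_\Z$.

(Z3) Let $I$ be simple, and let $x,x'\in(I\otimes\mathcal K)_+$ with $x'\ne0$. If $\rk_\tau(x)\le\frac12\rk_\tau(x')$ for all traces $\tau$, then $x\lesssim x'$ in the sense of Cuntz \cite{Ror,ERS}.
\end{NN}

\begin{NN}\label{simplecone}
Let $J$ be a simple subalgebra of a \CA, and let $g$ be a positive contraction commuting with $J$. Every ideal of $C_0(0,1]\otimes J$ has the form $C_0(U)\otimes J$. Hence there is a closed set $X\subset(0,1]$ such that $\|f(g)x\|=\|f|_X\|\,\|x\|$ for all $f\in C_0(0,1]$ and $x\in J$.
\end{NN}

\section{Colours of the ideal and of the quotient}

We use the following form of Arveson's Radon--Nikodym theorem. Let $D\subset B(H)$, and let $\theta:D\to B(H)$ be c.p.\ with ${\rm id}-\theta$ also c.p. Then $\theta(x)=Tx$ for a positive operator $T$ on $\overline{DH}$ which commutes with $D$, and hence with the multipliers of $D$.

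\begin{lem}\label{Lquot}
Suppose that $\dn A\le n$, and let $u\in I_\omega$. There are positive contractions $h\in I_\omega\cap E'$ and $v_0,\dots,v_n\in E_\omega\cap E'$ such that $hu=u$, $h+\sum_jv_j=1$, and each map $a\mapsto v_ja$ is monochromatic.
\end{lem}

\begin{proof}
We follow the proof of \cite[Proposition 2.9]{WZ}. Take a sequence of $(n+1)$-coloured approximations $(\phi_{j,k},\psi_{j,k})$ for $A$, and lift each $\phi_{j,k}$ to a c.p.c.\ order zero map into $E$. Choose $h_k$ far along a quasicentral approximate unit of $I$. By weak stability, we can arrange that $(1-h_k)^{1/2}\phi_{j,k}(\cdot)(1-h_k)^{1/2}$ is within $1/k$ of an order zero map. We can also arrange that $h=(h_k)$ commutes with $E$, that $hu=u$, and that the resulting monochromatic maps $\theta_j$ satisfy $\sum_j\theta_j(a)=(1-h)a$. Then ${\rm id}-\theta_j$ is c.p., so $\theta_j(a)=v_ja$, where $v_j=\theta_j(1)$ commutes with $E$.
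\end{proof}

\begin{lem}\label{Lideal}
Suppose that $\dn I\le n$, and let $S\subset E_\omega$ be a separable subalgebra containing $E$. For $0\le j\le n$ there are an ultraproduct $M_j$ of finite dimensional algebras, a map $\eta_j:M_j\to I_\omega$ induced by c.p.c.\ order zero maps into $I$, and a c.p.c.\ order zero map $\rho_j:S\to M_j$, such that the elements $l_j=\eta_j\rho_j(1)$ satisfy
\[
\eta_j\rho_j(a)=l_ja=al_j\ \ (a\in S),\qquad \sum_jl_j\le1,\qquad \sum_jl_jx=x\ \ (x\in S\cap I_\omega).
\]
If $I$ has real rank zero, the $\eta_j$ can be taken to be homomorphisms.
\end{lem}

\begin{proof}
Using a quasicentral approximate unit, choose a positive contraction $h\in I_\omega\cap S'$ which acts as a unit on $S\cap I_\omega$. Let $D=C^*(hS)\subset I_\omega$. By \cite[Proposition 3.2]{WZ}, the maps into the finite dimensional algebras in a system of approximations for $I$ can be chosen approximately of order zero. Reindexing gives $\eta_j$ and c.p.c.\ order zero maps $\rho_j':D\to M_j$ with $\sum_j\eta_j\rho_j'={\rm id}_D$. Then $\eta_j\rho'_j(x)=T_jx$, where $T_j$ commutes with the multipliers of $D$. Put $\rho_j(a)=\rho_j'(ha)$, so that $l_j=T_jh$ and $\sum_j l_j=h$.

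Suppose that $I$ has real rank zero, and let $\eta:M_d\to I$ be c.p.c.\ of order zero. Approximate $\eta(e_{11})$ by an element of finite spectrum in its hereditary subalgebra. This approximates $\eta$ by $\sum_it_i\pi_i$, where the $\pi_i:M_d\to I$ are orthogonal homomorphisms and $t_i\in(0,1]$. Do this for each block at each stage, with errors tending to $0$. Then replace the block by a direct sum of copies of it, $\eta$ by $\bigoplus_i\pi_i$, and $\rho$ by $\bigoplus_it_i\rho$.
\end{proof}

\begin{NN}\label{calc}
We call a triple $(\eta,\rho,l)=(\eta_j,\rho_j,l_j)$ a \emph{colour of $I$}. Unless stated otherwise, $S=E$. Write $M=M_j$. We compute in $(E_\omega)^{**}$, after extending $\hat\eta$ normally to $M^{**}$. Put
\[
r=\eta(1),\qquad \mu=\rho(1),\qquad m=\hat\eta(\mu).
\]
Then $l=rm$, and $l$ and $m$ have the same support projection $Q=\hat\eta\hat\rho(1)$. Since $al=la=\eta\rho(a)=l\,\hat\eta\hat\rho(a)$, we have
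\begin{equation}\label{Q}
aQ=Qa=\hat\eta\hat\rho(a)\qquad(a\in S).
\end{equation}
Thus $m$ commutes with $S$, and $\hat\eta\rho(a)=ma$. More generally, if $X$ commutes with $\eta(M)$ and $f\in C_0(0,1]$, then $Xf(m)$ commutes with $S$. We do not claim that $r$ commutes with $S$.
\end{NN}

\section{Merging two colours}

Lin's theorem \cite{Lin} says that almost commuting self-adjoint contractive matrices are near commuting ones, uniformly in their size. Thus two commuting self-adjoint elements of an ultraproduct of finite dimensional algebras have commuting self-adjoint lifts.

\begin{lem}\label{LLin}
Let $M$ be an ultraproduct of finite dimensional algebras, let $F$ be finite dimensional, and let $\chi:F\to M$ be c.p.c.\ of order zero. Let $y\in M$ be self-adjoint and commute with $\chi(F)$, and let $0<\lambda<1$. Then there is a projection $p\in M$, commuting with $y$ and $\chi(F)$, such that
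\[
\chi(1)p\ge\lambda p\quad\text{and}\quad\|\chi(1)(1-p)\|\le\lambda .
\]
\end{lem}

\begin{proof}
Let $e^\alpha_{ij}$ be matrix units for $F$, and put $z_\alpha=\chi(e^\alpha_{11})$. Take commuting self-adjoint lifts of $z_\alpha$ and $z_\alpha y$. The spectral projections of the lifts of $z_\alpha$ for $[\lambda,\infty)$ define a projection $q_\alpha\in M$. It commutes with $z_\alpha$ and $z_\alpha y$, and it satisfies $z_\alpha q_\alpha\ge\lambda q_\alpha$ and $\|z_\alpha(1-q_\alpha)\|\le\lambda$.

Let $f(t)=\min\{1,t/\lambda\}$. Then $f(z_\alpha)q_\alpha=q_\alpha$, and $f(z_\alpha)y\in C^*(z_\alpha,z_\alpha y)$. So $q_\alpha$ commutes with $y$. The element
\[
p=\sum_{\alpha,i}\hat\chi(e^\alpha_{i1})\,q_\alpha\,\hat\chi(e^\alpha_{1i})
\]
is unchanged if $\hat\chi$ is replaced by $f(\chi(1))\hat\chi$. Hence it lies in $M$, and it has the stated properties.
\end{proof}

\begin{NN}\label{overlap}
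Let $(\eta,\rho,l)$ be a colour of $I$, and let $\phi:F\to E$ be c.p.c.\ of order zero, with $F$ finite dimensional. Put $s=\phi(1)$. Apply Lemma \ref{LLin} to $\chi=\rho\phi$ and $y=\mu$, and put $P=\hat\eta(p)$. We think of $P$ as the overlap of the two colours.

Since $\chi(1)\le\mu$, we have $\mu p\ge\lambda p$. So $\mu p$ is invertible in $pMp$, and $p$ commutes with $\hat\rho\phi(x)$. Moreover,
\[
\chi'(x):=p\,\hat\rho\phi(x)=(\mu p)^{-1}\chi(x)
\]
defines a c.p.c.\ map $\chi':F\to M$. By \eqref{Q}, $P$ commutes with $\phi(F)$, with $m$ and with $r$, and
\begin{equation}\label{Pfacts}
\hat\eta\chi'(x)=P\phi(x),\qquad mP\ge\lambda P,\qquad\|(1-P)ms\|\le\lambda .
\end{equation}
If $X$ commutes with $\eta(M)$, then $XP$ also commutes with $\phi(F)$.
\end{NN}

The following is Theorem \ref{B}.

\begin{thm}\label{TRR0}
If $I$ has real rank zero, then $\dn E=\max\{\dn I,\dn A\}$.
\end{thm}

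\begin{proof}
Let $n$ be the maximum. By Lemma \ref{Lquot}, ${\rm id}_E$ is a point-norm limit of maps
\begin{equation}\label{split}
\beta+\sum_{j=0}^n\phi_j\psi_j ,
\end{equation}
where $\beta:E\to I$ and $\psi_j:E\to F_j$ are c.p.c., and $\phi_j:F_j\to E$ is c.p.c.\ of order zero. Take colours of $I$ in which the $\eta_j$ are homomorphisms. Since $\beta=\sum_jl_j\beta$, it suffices to show that each $\phi_j\psi_j+l_j\beta$ is monochromatic.

Drop the index $j$, fix $\lambda$, and use \ref{overlap}. Now $\hat\eta=\eta$ on $M$, so $l=m$ and $P\in I_\omega$. Put
\[
\theta_1=\eta\circ(\rho\beta+\chi'\psi)=l\beta+P\phi\psi,\qquad \theta_2=(1-P)\phi\psi .
\]
Both maps are monochromatic, and their sum is $\phi\psi+l\beta$. By \eqref{Pfacts},
\[
\|\theta_1(1)\theta_2(1)\|=\|\beta(1)\,m(1-P)s\,\hat\phi(\psi(1))\|\le\lambda .
\]
As $\lambda$ is arbitrary, Lemma \ref{Lorth} completes the proof.
\end{proof}

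For a general ideal, $P\phi$ does not take values in $E_\omega$. One pair of colours can still be merged, after the colour of the quotient has been multiplied by a suitable weight. This gives Theorem \ref{E}.

\begin{thm}\label{Tsum}
$\dn E\le\dn I+\dn A$.
\end{thm}

\begin{proof}
Let $n=\dn A$ and $n'=\dn I$, and approximate ${\rm id}_E$ by a map \eqref{split}. Let $e\in I_\omega\cap E'$ be a positive contraction which acts as a unit on $I$. Take colours $(\eta_i,\rho_i,l_i)$, $0\le i\le n'$, for $S=C^*(E,e)$. Put $h=\sum_il_i$ and $w=1-h+l_0$. Then $he=e$, $w\beta=l_0\beta$ and $1=w+\sum_{i\ge1}l_i$. So the inclusion of $E$ is approximated by
\[
a\mapsto\sum_{i=1}^{n'}l_ia+\sum_{j=1}^nw\phi_j\psi_j(a)+\big(w\phi_0\psi_0(a)+l_0\beta(a)\big).
\]
The first $n'+n$ terms are monochromatic, since $w$ is a positive contraction commuting with $E$. We show that the last term is monochromatic too. Drop the index $0$.

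Put $\chi_1=\rho\phi$ and $\chi(x)=\rho(e\phi(x))$. Apply Lemma \ref{LLin} to $\chi$ and $y=\chi_1(1)$, and put $P=\hat\eta(p)$. We have $\chi_1(x)\chi(1)=\chi_1(1)\chi(x)$, and $\chi(1)p$ is invertible in $pMp$. So $p$ commutes with $\chi_1(F)$. Also $\lambda P\le\hat\eta\chi(1)=me\phi(1)$, so $(1-h)P=0$.

Now $w\phi=(1-h)\phi+\eta\chi_1$. Hence $P$ commutes with $w\phi(F)$, and $Pw\phi=\eta(p\chi_1(\cdot))$. Therefore the maps
\[
\theta_1=\eta\circ(\rho\beta+p\chi_1\psi)=l\beta+Pw\phi\psi,\qquad\theta_2=(1-P)w\phi\psi
\]
are monochromatic, with sum $w\phi\psi+l\beta$. Since $l\beta(1)=\beta(1)le$ and $e(1-h)=0$,
\[
\|\theta_1(1)\theta_2(1)\|\le\|le(1-P)w\phi(1)\|=\|\eta(\rho(e))\,\eta((1-p)\chi_1(1))\|\le\|\mu\chi(1)(1-p)\|\le\lambda .
\]
Here we used $\rho(e)\chi_1(1)=\mu\chi(1)$. Apply Lemma \ref{Lorth}.
\end{proof}

\section{Thin elements and a uniqueness theorem}

\textbf{In this section $I$ is simple and $\Z$-stable, and has a nonzero trace.}

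\begin{df}
A positive contraction $d\in I_\omega$ is \emph{thin} if it is represented by positive contractions $d_k$ with the following property. For every nonzero $a\in I_+$ and every $K\in\mathbb N$, one has $d_k\otimes1_K\lesssim a$ for $\omega$-almost all $k$.
\end{df}

Fix a nonzero $e_0\in I_+$ of the form $(x-\frac12)_+$. By simplicity, $e_0$ is Cuntz below a finite multiple of any nonzero positive element. So, by (Z3), $d$ is thin provided that
\begin{equation}\label{thincrit}
\rk_\tau(d_k)\le \tfrac1k\,\rk_\tau(e_0)\quad\text{for all $k$ and all traces $\tau$.}
\end{equation}

\begin{lem}\label{Lthin}
Let $d\in I_\omega\cap I'$ be thin, let $a\in I_+$ have norm one, and let $K\in\mathbb N$. There are contractions $s_1,\dots,s_K\in I_\omega$ such that
\[
as_i=s_i,\qquad ds_i=0,\qquad s_i^*s_jd=\delta_{ij}d .
\]
\end{lem}

\begin{proof}
By reindexing, it suffices to solve the relations within $\ep\in(0,1)$. Put
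\[
a_0=\ep^{-1}(a-1+\ep)_+,\qquad f(t)=(1-t/\ep)_+,\qquad q_k=a_0^{1/2}f(d_k)a_0^{1/2}.
\]
Since $0\le a_0-q_k\lesssim d_k$, the nonzero element $x=(a_0-\frac12)_+$ satisfies $x\lesssim(q_k-\frac12)_+\oplus d_k$. For each nonzero trace, $0<\rk_\tau(x)<\infty$. For almost all $k$ we have $d_k\otimes1_{2K+1}\lesssim x$, and then
\[
\rk_\tau\big((q_k-\tfrac12)_+\big)\ge\rk_\tau(x)-\rk_\tau(d_k)\ge\tfrac{2K}{2K+1}\rk_\tau(x)\ge2K\,\rk_\tau(d_k).
\]
By (Z3), $d_k\otimes1_K\lesssim(q_k-\frac12)_+$.

Let $f_1:[0,1]\to[0,1]$ be continuous, zero near $0$, and equal to $1$ on $[\ep,1]$. There is a row $s^{(k)}$ of length $K$ over $I$ with
\[
s^{(k)*}s^{(k)}=f_1(d_k)\otimes1_K\quad\text{and}\quad s^{(k)}s^{(k)*}\in\Her\big((q_k-\tfrac12)_+\big).
\]
The entries $s_i$ of the resulting row over $I_\omega$ satisfy $\|s_i^*s_jd-\delta_{ij}d\|\le\ep$. They are fixed by $\min\{1,2q\}$, where $q=a_0f(d)$. The commuting elements $a$ and $d$ satisfy $a\ge1-\ep$ and $d\le\ep$ on the support of $q$. So $\|(1-a)s_i\|\le\ep$ and $\|ds_i\|\le\ep$.
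\end{proof}

The next lemma is standard.

\begin{lem}\label{LGlimm}
Let $J$ be a separable simple non-elementary \CA, and let $B\subset M(J)$ be a separable unital subalgebra. Let $\alpha:B\to M_r$ be unital c.p., let $\mathcal B\subset B$ be finite, and let $\ep>0$. There are $x_1,\dots,x_r\in J$ and $a\in J_+$ with $\|a\|=1$ such that $\|x_p^*bx_q-\alpha(b)_{pq}a^2\|<\ep$ for all $b\in\mathcal B$ and all $p,q$.
\end{lem}

\begin{proof}
An irreducible representation of $J$ extends to a faithful representation of $M(J)$ whose image contains no nonzero compact operator. By Glimm's lemma \cite[Lemma II.5.2]{Dav}, there are orthonormal vectors $\xi_p$ with $\langle b\xi_q,\xi_p\rangle$ close to $\alpha(b)_{pq}$ for $b\in\mathcal B$. By Kadison's transitivity theorem, $\xi_p=y_p\xi_1$ with $y_p\in J$. Let $a$ excise the pure state of $J$ given by $\xi_1$ on the elements $y_p^*by_q$ \cite[Proposition 2.2]{AAP}, and put $x_p=y_pa$.
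\end{proof}

\begin{df}
Put $\bE=(E_\omega)_\omega$ and $\bI=(I_\omega)_\omega$. An element of $\bE$ is represented by a sequence in $E_\omega$. We call it \emph{early} if the terms can be taken in $E$, and \emph{late} if they can be taken in $E_\omega\cap E'$. Early elements commute with late ones. The early elements form a copy of $E_\omega$, and we use the same language for multipliers of $I$.

Let $w\in\bE\cap E'$ be a positive contraction. A \emph{seed} for $w$ is a triple $(g,\zeta,\kappa)$, with $g$ and $\zeta$ early, such that:
\begin{enumerate}
\item $g\in I_\omega\cap E'$ is a positive contraction, and $\|gx\|=\|x\|$ for $x\in I$;
\item $\zeta:\Z\to M(I)_\omega$ is a unital homomorphism commuting with $I$ and $g$;
\item $\kappa\in\Z_+$ has spectrum $[0,1]$, and $wg=\zeta(\kappa)g$.
\end{enumerate}
\end{df}

A seed makes the homomorphism $C[0,1]\otimes E\to\bE$ given by $w$ as full as it can be on $I$. It may be very small, but it is large compared with any late thin element.

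\begin{thm}\label{Texcise}
Let $w\in\bE\cap E'$ be a positive contraction which has a seed. Let $d\in\bI$ commute with $w$ and be represented by a sequence of thin elements of $I_\omega\cap E'$. Put $c=(2d-1)_+$. Then there is a unitary $U\in\bE\cap E'$ such that $UwU^*=(1-c)w$.
\end{thm}

\begin{proof}
Fix $N\in\mathbb N$. Put $e=\min\{1,4d\}$, and put $w_i=(1-\frac iNc)w$ for $0\le i\le N$.

\emph{Step 1: there are $V_1,\dots,V_N\in\bI\cap E'$ such that}
\begin{equation}\label{copies}
V_i^*V_j=\delta_{ij}e^2,\qquad dV_i=0,\qquad wV_i=V_iw_i .
\end{equation}

Let $\bar E$ be the image of $E$ in $M(I)$, and let $B=C[0,1]\otimes\bar E$. Define unital homomorphisms
\begin{align*}
T&:B\to M(\bI), & T(f\otimes a)&=f(w)a,\\
\Omega&:B\to M_N(M(\bI)), & \Omega(f\otimes a)&={\rm diag}(f(w_1)a,\dots,f(w_N)a),\\
T_0&:B\to M(I\otimes\Z), & T_0(f\otimes a)&=a\otimes f(\kappa).
\end{align*}
The map $T_0$ is injective. Define $\iota:I\otimes\Z\to\bI$ by $\iota(x\otimes z)=x\zeta(z)$. By the definition of a seed and \ref{simplecone},
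\begin{equation}\label{seedeq}
\|g\iota(x)\|=\|x\|,\qquad T(b)g\iota(x)=g\iota(T_0(b)x)\qquad(x\in I\otimes\Z,\ b\in B).
\end{equation}

We look for a row $V=(V_1,\dots,V_N)$ over $\bI$ with $dV=0$ and $V^*T(b)V=e^2\Omega(b)$ for all $b\in B$. Since $e$ commutes with $\Omega(B)$, expanding $|T(b)V-V\Omega(b)|^2$ then shows that $T(b)V=V\Omega(b)$. This gives \eqref{copies}, and shows that the $V_i$ commute with $E$. By reindexing, it suffices to obtain the second equation within $2\ep$ on a finite set $\mathcal B$ containing $1$.

As $B$ is nuclear, there are unital c.p.\ maps $\alpha:B\to M_r$ and $\alpha':M_r\to B$ with $\|\alpha'\alpha(b)-b\|<\ep$ on $\mathcal B$. Apply Lemma \ref{LGlimm} to $T_0(B)\subset M(I\otimes\Z)$ with tolerance $\ep/r$, and put $z_p=g\iota(x_p)$ and $a'=g\iota(a)$. These elements are early, $a'$ is positive of norm one, and by \eqref{seedeq}
\begin{equation}\label{glimm}
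\|z_p^*T(b)z_q-\alpha(b)_{pq}a'^2\|<\ep/r\qquad(b\in\mathcal B).
\end{equation}
Let $K=rN$. Represent $a'$ by positive elements of $I$ of norm one, and apply Lemma \ref{Lthin} term by term. This gives $s_1,\dots,s_K\in\bI$ with $a's_i=s_i$, $ds_i=0$ and $s_i^*s_jd=\delta_{ij}d$.

The matrix $[e^2\Omega\alpha'(e_{pq})]_{p,q}$ is a positive element of $M_K(\overline{d\,\bI\,d})$. Its square root provides rows $y_{ip}$ of length $N$ over $\overline{d\,\bI\,d}$ such that $\sum_{i=1}^Ky_{ip}^*y_{iq}=e^2\Omega\alpha'(e_{pq})$. Put $t_p=\sum_is_iy_{ip}$. Then
\[
a't_p=t_p,\qquad dt_p=0,\qquad t_p^*t_q=e^2\Omega\alpha'(e_{pq}),\qquad\Big\|\sum_pt_p^*t_p\Big\|\le1 .
\]
Let $V=\sum_pz_pt_p$. Since $d$ is late, it commutes with each $z_p$, so $dV=0$. By \eqref{glimm}, for $b\in\mathcal B$ the element $V^*T(b)V$ is within $\ep$ of
\[
\sum_{p,q}\alpha(b)_{pq}t_p^*t_q=e^2\Omega\alpha'\alpha(b).
\]
This completes Step 1.

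\emph{Step 2: the rotation.} Put $V_0=e$, and now let $V=(V_0,V_1,\dots,V_N)$. Then $V^*V=e^2\otimes1_{N+1}$. Let $\Sigma$ be the cyclic shift $\xi_i\mapsto\xi_{i+1}$ on $\mathbb C^{N+1}$, with indices modulo $N+1$. Choose a continuous path $R:[0,1]\to U(N+1)$ which equals $1$ on $[0,\frac14]$ and equals $\Sigma$ on $[\frac12,1]$. Since $e^2(R(d)-1)=R(d)-1$, the element
\[
U=1+V(R(d)-1)V^*
\]
is a unitary in $\bE\cap E'$. Put
\[
\Lambda={\rm diag}(w_0,w_1,\dots,w_N),\qquad\Lambda'={\rm diag}(w_N,w_1,\dots,w_N).
\]
We have $wV=V\Lambda$. Since $cV_i=0$ for $i\ge1$, we also have $w_NV=V\Lambda'$. Moreover $V(\Lambda-\Lambda')V^*=ecwe=w-w_N$. Hence
\[
Uw-w_NU=V\big(R(d)\Lambda-\Lambda'R(d)\big)V^* .
\]
The middle factor is a matrix over the commutative algebra $C^*(1,d,w)$. Where $d\le\frac12$, we have $c=0$, so $\Lambda=\Lambda'$ is scalar and the factor vanishes. Where $d\ge\frac12$, we have $R(d)=\Sigma$, and
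\[
\Sigma\Lambda\Sigma^*={\rm diag}(w_N,w_0,\dots,w_{N-1})
\]
is within $1/N$ of $\Lambda'$. Thus $\|UwU^*-(1-c)w\|\le1/N$. As $N$ is arbitrary, reindexing gives an exact equivalence.
\end{proof}

\section{Extensions by simple ideals}

We keep the assumptions of Section 5 until Theorem \ref{Tsimple}. The proof of Theorem \ref{TRR0} used that $r=\eta(1)$ can be made to have finite spectrum. In general $r$ can only be made nearly constant between thin walls.

\begin{prop}\label{Pwalls}
Let $(\eta,\rho,l)$ be a colour of $I$, and let $F$ be finite dimensional. Let $\phi:F\to E$ be c.p.c.\ of order zero, let $\psi:E\to F$ and $\beta:E\to I$ be c.p.c., and let $\ep>0$. There is a thin element $d\in I_\omega\cap E'$, commuting with $l$, such that for $c=(2d-1)_+$ the map $(1-c)(\phi\psi+l\beta)$ is within $\ep$ of a monochromatic map $E\to E_\omega$.
\end{prop}

\begin{proof}
Take $\lambda$ from Lemma \ref{Lorth} for $\ep/2$, with $\lambda<\min\{1,\ep/2\}$. Choose an integer $L\ge2$ with $2/L\le\ep/2$. We use the notation of \ref{calc} and \ref{overlap}.

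\emph{The walls.} Let $\eta$ be induced by maps $\eta_k:G_k\to I$, arranged as in (Z1), and let $y$ be as in (Z2). Put $r_k=\eta_k(1)$ and $x_k=Lr_k-\zeta_k(y)$. For numbers $\ep_k\in(0,\frac12)$ to be chosen, let $W_k$ be the image of $x_k$ under the function
\[
t\mapsto\big(1-{\rm dist}(t,\{1,\dots,L\})/\ep_k\big)_+ .
\]
As a function of the commuting pair $(r_k,\zeta_k(y))$, the element $W_k$ vanishes where $r_k\le\frac1{2L}$. So $W_k\in I$. For each value of $r_k$, it is nonzero only on a set of values of $y$ of measure at most $2\ep_k$. By (Z2),
\[
\rk_\tau(W_k)\le2\ep_k\,\rk_\tau\big((r_k-\tfrac1{2L})_+\big)\quad\text{for all traces }\tau .
\]
The element $(r_k-\frac1{2L})_+$ is Cuntz below a finite multiple of $e_0$. So we may choose $\ep_k$ small enough that $W_k$ satisfies \eqref{thincrit}.

Put $W=(W_k)$, $f(t)=\min\{1,t/\lambda\}$ and $d=Wf(m)$. Let $\mu_k\in G_k$ be positive contractions representing $\mu$. Then $d$ is represented by the elements $W_k\hat\eta_k(f(\mu_k))\in I$, which lie below $W_k$. So $d$ is thin. By \ref{calc}, it commutes with $E$ and with $l$.

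\emph{The regions between the walls.} The element $1-(2W_k-1)_+$ is a function of $x_k$ which vanishes at $1,\dots,L$. For $1\le i<L$, let $X_{i,k}\in I$ be its part on the interval $(i,i+1)$. Put
\[
X_i=(X_{i,k})_k,\qquad X=\sum_iX_i,\qquad Y=\sum_i\tfrac iLX_i .
\]
The $X_i$ are pairwise orthogonal and commute with $\eta(M)$. The remainder $X_0=1-(2W-1)_+-X$ is positive and orthogonal to $X$. Where $i<x_k<i+1$, we have $0\le r_k-\frac iL\le\frac2L$, and where $x_k<1$, we have $r_k\le\frac2L$. Therefore
\begin{equation}\label{step}
\|(1-(2W-1)_+)r-Y\|\le2/L .
\end{equation}

\emph{The two pieces.} Put $z=1-c-XP$, and define
\begin{align*}
\theta_1(a)&=\sum_{i=1}^{L-1}X_i\,\hat\eta\big(\tfrac iL\rho\beta(a)+\chi'\psi(a)\big)=Ym\beta(a)+XP\phi\psi(a),\\
\theta_2(a)&=z\phi\psi(a).
\end{align*}
The map $(g_i)_i\mapsto\sum_iX_{i,k}\hat\eta_k(g_i)$, from $L-1$ copies of $G_k$ into $I$, is c.p.c.\ of order zero. So $\theta_1$ is monochromatic, of norm at most $2$.

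By \eqref{Pfacts}, $f(m)P=P$. Hence $zP=X_0P$ and $z(1-P)=(1-c)(1-P)$. So $z$ is a positive contraction, and $X_iPz=0$ for $i\ge1$. By \ref{overlap}, $z$ commutes with $\phi(F)$. Also $z\phi=(1-c)\phi-X\hat\eta\chi'$ takes values in $E_\omega$. Thus $z\phi$ is c.p.c.\ of order zero, and $\theta_2$ is monochromatic.

We have
\[
\theta_1+\theta_2-(1-c)(\phi\psi+l\beta)=\big(Y-(1-c)r\big)m\,\beta .
\]
The elements $Y$, $c$, $r$ and $m$ commute. Where $m\ge\lambda$, we have $c=(2W-1)_+$, and \eqref{step} applies. Where $m<\lambda$, the coefficient of $\beta$ has norm at most $\lambda$. So the difference has norm at most $\ep/2$.

Finally, $Ym$ commutes with $E$, $XP$ commutes with $\phi(F)$, and $XPz=YPz=0$. Hence
\[
\theta_1(1)\theta_2(1)=\beta(1)\,Yz\,(1-P)ms\,\hat\phi(\psi(1)),
\]
which has norm at most $\lambda$ by \eqref{Pfacts}. Lemma \ref{Lorth} completes the proof.
\end{proof}

\begin{lem}\label{Lseed}
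There are positive contractions $u,g\in I_\omega\cap E'$ such that $ug=g$, $\|gx\|=\|x\|$ for $x\in I$, and $a\mapsto ua$ is a monochromatic map $E\to I_\omega$.
\end{lem}

\begin{proof}
Some colour $(\eta,\rho,l)$ of $I$ satisfies $lI\neq0$. Let $X$ be the set given by \ref{simplecone} for $l$ and $I$, and let $t=\max X$. Let $(e_i)$ be a quasicentral approximate unit of $I$ with $e_{i+1}e_i=e_i$. Let $f_i:[0,1]\to[0,1]$ be continuous, with $f_i(t)=1$ and $f_i=0$ on $[0,t-\frac t{2i}]$. Put
\[
u_i=t^{-1}le_{i+1},\qquad g_i=f_i(l)e_i .
\]
These are positive contractions, and $\|u_ig_i-g_i\|\le1/i$. They commute asymptotically with $E$, and $\|g_ix\|=\|e_ix\|\to\|x\|$ for $x\in I$. The map $a\mapsto t^{-1}\eta\rho(e_{i+1}^{1/2}ae_{i+1}^{1/2})$ is monochromatic and contractive, and it differs from $a\mapsto u_ia$ by a map which tends pointwise to $0$. Now reindex.
\end{proof}

The following is Theorem \ref{A}.

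\begin{thm}\label{Tsimple}
If $I$ is simple, then $\dn E=\max\{\dn I,\dn A\}$.
\end{thm}

\begin{proof}
Let $n<\infty$ be the maximum. By Theorem \ref{TRR0}, we may assume that $I$ does not have real rank zero. Then $I$ is not AF, so $n\ge1$. Being non-elementary, $I$ is $\Z$-stable \cite{Win,Tik}. It has a nonzero trace, since otherwise it would be purely infinite \cite{Ror} and so of real rank zero \cite{Zh}. Thus the assumptions of Section 5 hold.

We first plant a seed in every colour. Take $u$ and $g$ from Lemma \ref{Lseed}. By (Z1), choose $\zeta=(\zeta_k)$ commuting with $I$, $uE$ and $gE$, such that $\zeta_k$ commutes with the $k$-th order zero map representing $a\mapsto ua$. Choose $\kappa_0,\dots,\kappa_n\in\Z_+$ with sum $1$, each with spectrum $[0,1]$. Since $n\ge1$, we can take a partition of unity in $C^*(1,y)\cong C[0,1]$. Then $u\zeta(\kappa_j)$ commutes with $E$, and $a\mapsto u\zeta(\kappa_j)a$ is monochromatic.

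Take $h,v_0,\dots,v_n$ from Lemma \ref{Lquot}, with $hu=u$. Since $v_j\le1-h$, we have $v_ju=0$. Put
\[
v_j'=v_j+u\zeta(\kappa_j),\qquad b=h-u .
\]
These are positive contractions in $E_\omega\cap E'$, with $b\in I_\omega$ and $b+\sum_jv_j'=1$. By Lemma \ref{Lorth}, $a\mapsto v_j'a$ is monochromatic. Moreover,
\begin{equation}\label{planted}
v_j'g=\zeta(\kappa_j)g,\qquad bg=0 .
\end{equation}

Regard all these elements as early elements of $\bE$. Take colours $(\eta_j,\rho_j,l_j)$ of $I$ for $0\le j\le n$, and regard $l_j\in I_\omega\cap E'$ as the late element given by the constant sequence $(l_j,l_j,\dots)$. Put
\[
w_j=v_j'+l_jb\in\bE\cap E' .
\]
Since $\sum_jl_j$ acts as a unit on $I$, we have $\sum_jl_jb=b$. So the $w_j$ are positive and $\sum_jw_j=1$. It remains to show that each map $a\mapsto w_ja$ is monochromatic. By \eqref{planted}, $(g,\zeta,\kappa_j)$ is a seed for $w_j$.

Fix $j$. Let $a\mapsto v_j'a$ be induced by maps $\phi_k\psi_k:E\to E$, with $\psi_k$ c.p.c.\ and $\phi_k$ c.p.c.\ of order zero. Represent $b$ by positive contractions $b_k\in I$, and put $\beta_k(a)=b_k^{1/2}ab_k^{1/2}$. Apply Proposition \ref{Pwalls} to $\phi_k,\psi_k,\beta_k$ and the $j$-th colour, with $\ep=1/k$. This gives thin elements $d^{(k)}\in I_\omega\cap E'$ commuting with $l_j$.

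The element $d=(d^{(k)})\in\bI$ commutes with $w_j$. Put $c=(2d-1)_+$. The map $a\mapsto(1-c)w_ja$ is induced by the maps
\[
\big(1-(2d^{(k)}-1)_+\big)(\phi_k\psi_k+l_j\beta_k):E\to E_\omega ,
\]
so it is monochromatic. By Theorem \ref{Texcise}, it is unitarily equivalent to $a\mapsto w_ja$. Hence the latter map is monochromatic, and $\dn E\le n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Let $0=I_0\subset I_1\subset\dots\subset I_q=I$ be the composition series. Each $I_i$ is an ideal of $E$. By Theorems \ref{TRR0} and \ref{Tsimple},
\[
\dn E/I_{i-1}=\max\{\dn I_i/I_{i-1},\ \dn E/I_i\}\qquad(1\le i\le q).
\]
Since $\dn I_i/I_{i-1}\le\dn I$, the formula follows. An algebra with finitely many ideals has a finite composition series with simple subquotients. Each of these has nuclear dimension $0$, $1$ or $\infty$ \cite{CETWW,CE}, which gives the last statement.
\end{proof}

\begin{rem}\label{Rend}
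Theorem \ref{Tsimple} applies in particular to all the extensions classified in \cite{GLN}, provided that the ideal is separable. Their nuclear dimension does not depend on their class in $KK(A,M(I)/I)$.

Simplicity enters the proof mainly because one seed must dominate all the walls. For an ideal such as $C_0(0,1]\otimes\Z$, the walls can reach primitive ideals at which the seed vanishes, and our argument gives only Theorem \ref{Tsum}. We do not know whether \eqref{max} holds for all extensions by such ideals.
\end{rem}

\end{document}
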